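\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\Tr}{\operatorname{Tr}}
\allowdisplaybreaks

\begin{document}

\title[The critical endpoint of the Potts model]{On the critical endpoint of the high-dimensional Potts model with an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Curie-Weiss-Potts model with an external field, a line of first-order transitions ends at a critical point with non-Gaussian fluctuations. We prove that the nearest-neighbour Potts model on $\Z^d$ has such an endpoint for all $q\ge100$ and all $d$ above an absolute constant. Near this point Landau's cubic equation of state holds, with critical exponents $1/2$, $1$ and $3$. At the point itself, on a torus with $n$ sites, the number of spins of the favoured colour obeys a quartic limit law, with a Kolmogorov bound of order $n^{-1/4+O(1/d)}$. No symmetry locates the endpoint. We construct it by a renormalization flow with dimension-free estimates, which applies to general small multi-spin perturbations of the Ising model.
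\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Potts model and its mean field approximation}
Let $\Lambda=(\Z/L\Z)^d$ with $L\ge5$, and let $n=L^d$. The Potts model at inverse temperature $\beta$ in the field $h$ gives a configuration $\sigma\in\{1,\dots,q\}^\Lambda$ the probability
\begin{equation}\label{potts}
P_{\beta,h,L}(\sigma)=\frac1{Z_{\beta,h,L}}\exp\Bigl(\frac\beta{2d}\sum_{xy}\delta_{\sigma_x,\sigma_y}+h\sum_x\delta_{\sigma_x,1}\Bigr),
\end{equation}
where the first sum runs over nearest-neighbour edges. We study $N_1=\sum_x\delta_{\sigma_x,1}$. The pressure $\lim_{L\to\infty}n^{-1}\log Z_{\beta,h,L}$ is convex in $h$. Its one-sided derivatives $\rho_-(\beta,h)\le\rho_+(\beta,h)$ are the extreme densities of the first colour. We write $\rho$ when they agree, and speak of a first-order transition when they do not.

On the complete graph one obtains the Curie-Weiss-Potts model. For $q>2$ it has first-order transitions on the line $h=\log(q-1)-\beta\frac{q-2}{2(q-1)}$, which starts at $h=0$ and ends at
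$$
\beta_0=4\,\frac{q-1}q,\qquad h_0=\log(q-1)-2\,\frac{q-2}q,
$$
see \cite{BCC,BGRW}. Extending \cite{EN,EW}, Gandolfo, Ruiz and Wouts \cite{GRW} showed that at $(\beta_0,h_0)$ the variable $n^{-3/4}(N_1-n/2)$ has a limit with density proportional to $\exp(-4x^4/3)$. Eichelsbacher and Martschink \cite{EM} obtained the rate $n^{-1/4}$ by Stein's method.

The mean field model is meant to predict the behaviour of \eqref{potts}, and its prediction of a first-order transition has been confirmed in several regimes. This was done for large $q$ and small fields in \cite{BBL}, and for large $d$ or spread-out interactions by Biskup and Chayes \cite{BC} and Biskup, Chayes and Crawford \cite{BCC}. These methods need a jump that exceeds a fixed error, so they stop short of the endpoint. That the line ends at a critical point is stated as an expectation in \cite[Section 2.2]{BCC}; see \cite{KS} for simulations.

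Mean field critical behaviour is known for the Ising model in $d>4$ \cite{A,AF,Sa}. For weakly coupled $|\varphi|^4$ models it is known together with limit laws on tori \cite{BBS,MPS,Pa}. In these models a symmetry forces the critical field to be zero. At the Potts endpoint, as at a liquid-gas critical point, the merging phases are not related by a symmetry, and both $\beta$ and $h$ have to be tuned. We know of no earlier construction of this point on any lattice $\Z^d$.

\subsection{Statement of the results}
Throughout this subsection $q\ge100$ is an integer and $d\ge d_0$, where $d_0$ is an absolute constant. The dimension stays fixed in all limits.

\begin{theorem}\label{T1}
There are numbers $\beta_*,h_*,\rho_*,\varsigma,A,B$, which differ by $O(1/d)$, uniformly in $q$, from
$$
\beta_0,\quad h_0,\quad \frac12,\quad -\frac{q-2}{2(q-1)},\quad \frac{16}3,\quad \frac q{q-1}
$$
respectively, with the following properties.
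\begin{enumerate}
\item There is no first-order transition for $0\le\beta\le\beta_*$ and $h\in\R$. For $\beta<\beta_*$ the function $\rho(\beta,\cdot)$ is continuously differentiable, and
$$
\sup_h\partial_h\rho(\beta,h)\sim\frac1{B(\beta_*-\beta)}\qquad\text{as }\beta\uparrow\beta_*.
$$
\item If $x\mapsto\frac A4x^4-\frac B2\tau x^2-yx$ has a unique global minimizer $x(\tau,y)$, that is, if $\tau\le0$ or $y\ne0$, then
$$
\lim_{\epsilon\downarrow0}\frac{\rho_\pm(\beta_*+\tau\epsilon^2,\;h_*+\varsigma\tau\epsilon^2+y\epsilon^3)-\rho_*}\epsilon=x(\tau,y).
$$
In particular, $\rho(\beta_*,h)-\rho_*\sim((h-h_*)/A)^{1/3}$ as $h\to h_*$.
\end{enumerate}
\end{theorem}

The next result shows that first-order transitions persist all the way to $(\beta_*,h_*)$.

\begin{theorem}\label{T2}
There is an absolute constant $\delta>0$ such that for every $\beta\in(\beta_*,\beta_*+\delta)$ a first-order transition occurs at some field $h_T(\beta)$. As $\beta\downarrow\beta_*$,
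\begin{align*}
h_T(\beta)&=h_*+\varsigma(\beta-\beta_*)+o\bigl((\beta-\beta_*)^{3/2}\bigr),\\
\rho_\pm(\beta,h_T(\beta))-\rho_*&\sim\pm\sqrt{B(\beta-\beta_*)/A}.
\end{align*}
\end{theorem}

Finally we obtain the lattice version of the quartic limit theorem of \cite{GRW,EM}. The parameters are those of the infinite lattice and do not depend on $L$.

\begin{theorem}\label{T3}
Let $Z_A$ have density proportional to $\exp(-Ax^4/4)$. There are an absolute constant $\kappa$ and a constant $C_d$ such that
$$
\sup_{t\in\R}\Bigl|P_{\beta_*,h_*,L}\Bigl(\frac{N_1-\rho_*n}{n^{3/4}}\le t\Bigr)-P(Z_A\le t)\Bigr|\le C_d\,n^{-1/4+\kappa/d}.
$$
Here $d_0>4\kappa$, so the bound tends to zero.
\end{theorem}

\begin{remark}
We expect an endpoint for all $q\ge3$, but prove its existence only for $q\ge100$. This restriction is used only in Lemma \ref{reduce}. Some restriction is natural for a method that treats all fields at once, since for $q=4$ the mean field model has a transition at $\beta_0$ and a negative field \cite{BCC}. For $\beta>\beta_*$ we do not exclude additional jumps that are invisible on the scale of Theorem \ref{T1}(2).
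\end{remark}

Section 2 describes the method and states an abstract theorem on perturbed Ising models. Section 3 contains the auxiliary results, of which Proposition \ref{cov} is the main one. The theorems are proved in Section 4, and some random walk estimates in the Appendix.

\section{The flow method}

Let $|x|$ be the graph distance from $0$, let $D$ be the transition matrix of simple random walk on $\Lambda$, and put $\Delta=I-D$. \emph{Invariant} means invariant under translations, coordinate reflections and coordinate permutations. We consider spins $s\in\{-1,1\}^\Lambda$ with weight
\begin{equation}\label{ising}
\exp\Bigl(\frac b2\langle s,Ds\rangle+\Phi_b(s)+H\sum_xs_x\Bigr),
\end{equation}
and denote the limiting pressure by $p(b,H)$.

\medskip\noindent
\textbf{Condition $(a,M)$.} The interaction $\Phi_b=\sum_X\Phi_{b,X}$ is invariant. The sum runs over connected sets $X\subset\Lambda$, the term $\Phi_{b,X}$ depends only on the spins in $X$, and the terms with $|X|<L/2$ do not depend on $L$. Each term is real for real $b$ and holomorphic in the complex $a$-neighbourhood of $[0,1]$, where
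$$
\sum_{X\ni0}e^{a|X|}\sup_s|\Phi_{b,X}(s)|\le Md^{-2}.
$$

No spin-flip symmetry, sign condition or reflection positivity is assumed. Let $U^{\rm CW}(b,m)=\mathcal I(m)-bm^2/2$ be the Curie-Weiss free energy, where $\mathcal I$ is the Legendre transform of $\log(2\cosh)$.

\begin{theorem}\label{abs}
Assume Condition $(a,M)$ for some $a,M>0$, and let $d\ge d_0(a,M)$. There are $b_*=1+\frac1{2d}+O(d^{-2})$ and a function $U$ on $[0,b_*]\times[-1,1]$ with the following properties.
\begin{enumerate}
\item $U-U^{\rm CW}=O(1/d)$ uniformly, and in $C^6$ on $\{|m|\le1/2\}$. On this set $\partial_m^2U$ vanishes at exactly one point, which has the form $(b_*,m_*)$.
\item For $b\le b_*$ the function $U(b,\cdot)$ is strictly convex, and $p(b,H)=\max_m\{Hm-U(b,m)\}$ for all $H\in\R$.
\item Let $H_*=\partial_mU(b_*,m_*)$ and $A'=\partial_m^4U(b_*,m_*)/6$. At $(b_*,H_*)$, the Kolmogorov distance between $n^{-3/4}\sum_x(s_x-m_*)$ and $Z_{A'}$ is at most $C_dn^{-1/4+\kappa/d}$.
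\end{enumerate}
\end{theorem}

For $\Phi=0$, part (3) is the case of large $d$ and $\beta=\beta_c$ of the limit law conjectured in \cite{LPS}.

\subsection{The flow}
We switch on the coupling $bD$ gradually, leaving the long wavelengths for last. Fix a large even integer $\ell_0$, to be chosen in Section 4, and put
$$
\ell_j=4^j\ell_0,\qquad \mu_j=\frac1{100\,\ell_j},\qquad R_j=\mu_jD^{\ell_j}\frac{I+D}2,\qquad J_j=bD-R_j.
$$
We require $\mu_0\le a$ and $0\le b\le1+\mu_0/8$. \emph{Step $j\ge0$} is the path $J=J_{j-1}+tK$, $t\in[0,1]$, where $K=J_j-J_{j-1}$ and $J_{-1}=0$. For an arbitrary field $H\in\R^\Lambda$ let
$$
W(H)=\log\sum_s\exp\bigl(\tfrac12\langle s,Js\rangle+\Phi_b(s)+\langle H,s\rangle\bigr),\qquad\Gamma=\nabla^2W.
$$

Call $J$ \emph{regular} if $I+J\Gamma(H)$ is invertible for all $H$. Then $H\mapsto\psi=H+J\nabla W(H)$ is a proper local diffeomorphism of $\R^\Lambda$, hence a global one, and we define
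$$
F(\psi)=W(H)+\tfrac12\langle\nabla W(H),J\nabla W(H)\rangle.
$$
Write $F''$ for the Hessian. Differentiation gives $\nabla F(\psi)=\nabla W(H)$ and
\begin{equation}\label{id}
(I+J\Gamma)^{-1}=I-JF'',\qquad (I-F''J)\Gamma=F'',\qquad\partial_tF=\tfrac12\Tr(K\Gamma).
\end{equation}

The flow of $W$ is Polchinski's equation; see \cite{BK,BBD} for its rigorous use, including the stochastic representation needed below. The last identity in \eqref{id} is a form of the equations of Plefka \cite{Pl} and Wetterich \cite{We}. Starting such a flow from independent sites is an idea from the physics literature \cite{PR,MD}.

The proof is a bootstrap. A sharp bound on $\Gamma$, valid for all fields, implies that the higher cumulants grow at most like a power of $\ell_j$ that does not depend on $d$. In high dimensions the entries of $K$ are much smaller than the inverse of this power, so $F$ hardly moves. This information on $F$ in turn yields the sharp bound on $\Gamma$. For the Ising model a bound valid for all fields follows from the inequality of \cite{DSS}, which is not available here.

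\subsection{Norms and the basic estimate}
For a matrix $K$ put
$$
\|K\|_\alpha=\max_x\sum_y|K(x,y)|e^{\alpha|x-y|},\qquad|K|_\infty=\max_{x,y}|K(x,y)|.
$$
Functions on $\Lambda$ are identified with diagonal matrices. For $y=(y_1,\dots,y_l)$, let $\mathrm t(y)$ be the least number of edges of a connected subgraph containing all $y_r$. For a function $E$ of $b$ and of a field $H$, define at each given $b$
\begin{equation}\label{norm}
S^\alpha_{p,i,l}(E)=\sup_{H,\,y_1}\sum_{y_2,\dots,y_l}e^{\alpha\mathrm t(y)}\sum_{r=1}^l|H_{y_r}|^p\,\bigl|\partial_b^i\partial_{y_1}\cdots\partial_{y_l}E\bigr|
\end{equation}
if $l\ge1$, and $S^\alpha_{p,i,0}(E)=n^{-1}\sup_H|\partial_b^iE|$. Let $\|E\|_{\alpha,k}$ be the maximum over $p,i,l\le k$. The same notation is used for functions of $\psi$. The weights in the successive steps are
$$
\alpha_0=\mu_0/16,\qquad\alpha_j=d^{-2}\ell_j^{-1/2}\quad(j\ge1).
$$

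Constants $C,c$ and those in $O(\cdot)$ may depend on $a,M,\ell_0$ and on the orders $p,i,l,k$. They never depend on $d,L,j$. Constants $C_d$ may also depend on $d$. \emph{Exponents denoted by $\kappa$ depend only on the orders.} We always take $d$ large after $\ell_0$ has been fixed.

Let $F_j$ be the function $F$ at $J=J_j$. For $\psi\in\R$ put
$$
f_j(b,\psi)=n^{-1}F_j(\psi\mathbf 1),\qquad\chi_j(b)=\max_\psi\partial_\psi^2f_j(b,\psi).
$$
With $v_x=1-\tanh^2\psi_x$, let
$$
F^\circ(\psi)=\sum_x\log(2\cosh\psi_x)+\frac{b^2}{8d}\langle v,Dv\rangle.
$$

\begin{prop}\label{flow}
There is a choice of $\ell_0$ such that the following holds for $d\ge d_0(a,M)$.
\begin{enumerate}
\item Step $0$ is regular, and $E_0=F_0-F^\circ$ satisfies $\|E_0\|_{\alpha_0,8}\le\varepsilon_0:=Cd^{-2}$.
\item Let $j\ge1$ and $\ell_j\le L^3$, and suppose that
\begin{equation}\label{adm}
b\chi_{i-1}(b)\le1+\mu_i/4\qquad\text{for }1\le i\le j.
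\end{equation}
Then step $j$ is regular, $\|\Gamma(H)\|_{\alpha_j}\le40/\mu_j$ for all $H$ throughout this step, and $E_j=F_j-F_{j-1}$ satisfies
\begin{equation}\label{Ej}
\|E_j\|_{\alpha_j,8}\le C\ell_j^\kappa\,|R_{j-1}-R_j|_\infty\le\varepsilon_j:=(d\ell_j)^{-20}.
\end{equation}
\end{enumerate}
\end{prop}

\section{Auxiliary results}

We use the cluster expansion \cite{KP} in the following form. Consider polymers $\gamma$ with connected supports of size $|\gamma|$, which are compatible when their supports are disjoint. Suppose that their activities satisfy $\sum_{\gamma\ni x}|\zeta(\gamma)|e^{2c|\gamma|}\le\eta\le c$ for all $x$. Then the logarithm of the partition function is the absolutely convergent sum of the cluster terms. The terms whose support $X$ contains a given site, weighted by $e^{c|X|}$, have absolute sum $O(\eta)$.

Our first lemma sums out the colours $2,\dots,q$. For an analogous reduction on locally tree-like graphs see \cite{BBC}.

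\begin{lemma}\label{reduce}
Let $q\ge100$, $Q=q-1$, $w=e^{\beta/2d}-1$ and
$$
b(\beta)=\frac\beta4+\frac d2\log\Bigl(1+\frac wQ\Bigr),\qquad c_1(\beta)=\frac\beta4-\frac d2\log\Bigl(1+\frac wQ\Bigr)-\frac12\log Q.
$$
For large $d$ and $0\le b(\beta)<1.01$, the law of $s_x=2\delta_{\sigma_x,1}-1$ under \eqref{potts} is \eqref{ising} with $b=b(\beta)$ and $H=h/2+c_1(\beta)$. Condition $(a,M)$ holds with $a=0.01$ and an absolute constant $M$.
\end{lemma}

\begin{proof}
Put $z=w/(Q+w)$. On each edge inside $\mathcal A=\{x:s_x=-1\}$ write
$$
1+w\delta_{\sigma_x,\sigma_y}=(1+w/Q)\bigl(1+z(Q\delta_{\sigma_x,\sigma_y}-1)\bigr).
$$
The factors $1+w/Q$, the factors $1+w$ on edges outside $\mathcal A$, the field term and the number $Q^{|\mathcal A|}$ of colourings together give the pair and field terms of \eqref{ising}. What remains is the average $e^{\Phi}$ of the product of the second factors over uniform colourings of $\mathcal A$.

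Expand this product, writing $Q\delta-1$ as the sum of the nontrivial characters of $\Z/Q\Z$. This gives a gas of connected subgraphs $\gamma$ of $\mathcal A$. If $\gamma$ has $k$ vertices and $r$ edges, its activity is $z^r$ times its number of nowhere-zero $\Z/Q\Z$-flows. It vanishes if $\gamma$ has a bridge, and is always bounded by $|z|^rQ^{r-k+1}=Q|z|^k(Q|z|)^{r-k}$.

On $|\beta|\le5$ we have $b(\beta)=\beta q/(4Q)+O(1/d)$. So $\beta$ is a holomorphic function of $b$ in the required domain, and there $2dQ|z|\le4.05$. A bridgeless $\gamma\ni0$ has a spanning subgraph with $k$ edges, consisting of a cycle through $0$ with trees attached. Summing over the at most $dk$ further edges gives a factor at most $(1+Q|z|)^{dk}\le e^{2.025k}$.

Let $y=|z|e^{2.125}$, so that $2dye\le93/Q<1$. Trees with a given root and weight $y$ per edge have total weight at most $e$, because $(1+ye)^{2d}\le e$. There are at most $3(2d)^{l-2}$ cycles of length $l\ge4$ through $0$, since $|D^l|_\infty\le|D^4|_\infty\le3(2d)^{-2}$. Hence
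$$
\sum_{\gamma\ni0}|\zeta(\gamma)|e^{0.1|\gamma|}\le\frac{3Q}{4d^2}\sum_{l\ge4}(93/Q)^l=O(d^{-2}),
$$
uniformly in $Q\ge99$. Take $\Phi_{b,X}$ to be $1_{X\subset\mathcal A}$ times the sum of the cluster terms with support $X$.
\end{proof}

\begin{lemma}\label{init}
At $J=0$ we have $\|W-\sum_x\log(2\cosh H_x)\|_{\alpha_0,k}\le Cd^{-2}$ for every $k$.
\end{lemma}

\begin{proof}
The difference is the logarithm of the expectation of $\prod_X(1+(e^{\Phi_{b,X}}-1))$ for independent spins with means $\vartheta_x=\tanh H_x$. Expand the product and merge overlapping sets into polymers $Y$. Allowing each $\vartheta_x$ to be complex and within distance $a/8$ of $[-1,1]$ costs a factor $e^{a|Y|/8}$. Summing over trees of overlapping sets gives $\sum_{Y\ni0}e^{a|Y|/2}\sup_\vartheta|\zeta(Y)|\le Cd^{-2}$.

Now apply the cluster expansion and Cauchy's estimates in $b$ and $\vartheta$. A term with support $X$ contributes only if $y\subset X$, and then $\mathrm t(y)\le|X|$. Each derivative $\partial_{y_r}$ produces a factor $1-\vartheta_{y_r}^2$, which absorbs $|H_{y_r}|^p$.
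\end{proof}

The next lemma passes from the covariance to all cumulants.

\begin{lemma}\label{cum}
Fix $b$. Suppose that, up to some time in step $j$ and for all $H$, we have $\|\Gamma\|_{\alpha_0}\le C$ in step $0$ and $\|\Gamma\|_{\alpha_i}\le40/\mu_i$ in each step $i\ge1$. Then at that time
\begin{equation}\label{cumb}
S^{\alpha_j}_{p,i,l}(W)\le C\ell_j^\kappa\qquad\text{if }l\ge2,\text{ or if }l=1\text{ and }p=0.
\end{equation}
If moreover $J$ is regular and $\sup_\psi\|F''\|_{\alpha_j}\le2$, then for any matrix $K'$ not depending on $b$, the function $\Tr(K'\Gamma)$ of $(b,\psi)$ satisfies
\begin{equation}\label{trace}
\|\Tr(K'\Gamma)\|_{\alpha_j,k}\le C\ell_j^\kappa|K'|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
In a step $j'\ge1$ we have $\|K\|_{\alpha_{j'}}\le15\mu_{j'}$ by \eqref{Dk} below, and we put $\bar K=K+15\mu_{j'}I$. In step $0$ we put $\bar K=K+2I$. Then $\bar K$ is nonnegative definite. Since $s_x^2=1$,
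$$
\partial_tW=\tfrac12\sum_{x,y}\bar K(x,y)(\partial_x\partial_yW+\partial_xW\,\partial_yW)-\text{const}.
$$
Let $\mathcal L=\frac12\sum\bar K(x,y)\partial_x\partial_y+\langle\bar K\nabla W,\nabla\rangle$. Let $u=\partial^{\mathcal J}W$, where $\mathcal J$ is a list of $i$ derivatives in $b$ and derivatives at $y_1,\dots,y_l$. Then
\begin{equation}\label{tree}
(\partial_t-\mathcal L)u=\tfrac12\sum_{\emptyset\ne\mathcal J'\subsetneq\mathcal J}\langle\nabla\partial^{\mathcal J'}W,\bar K\nabla\partial^{\mathcal J\setminus\mathcal J'}W\rangle.
\end{equation}
In step $0$ there are further terms from $\partial_bK=D$, in which $W$ carries only $i-1$ derivatives in $b$. For $\phi=H_{y_r}^p$ we have
$$
(\partial_t-\mathcal L)(\phi u)=\phi(\partial_t-\mathcal L)u-u\mathcal L\phi-\langle\nabla\phi,\bar K\nabla u\rangle.
$$
The last two terms have smaller $p$, as $|\partial_xW|\le1$.

The operator $\mathcal L$ generates a diffusion with bounded smooth drift, and this diffusion is the same for all $y$. By the Feynman-Kac formula, $S_{p,i,l}$ therefore increases by at most the time integral of the corresponding norm of the right-hand side. The length $\mathrm t(y)$ is subadditive when two trees are joined. So the norm of each product in \eqref{tree} is at most $\|\bar K\|_\alpha$ times the product of the norms of its factors, with the weight $\phi$ placed on one of them.

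Order the triples $(p,i,l)$ lexicographically. The cases $(0,0,1)$ and $(0,0,2)$ are known. For any other triple, a term on the right either involves only earlier triples, or contains the current one once, multiplied by $\bar K\Gamma$. The product $\|\bar K\|_\alpha\|\Gamma\|_\alpha$ is at most $C$ in step $0$ and at most $1200$ afterwards. The $\alpha_j$ decrease, so Gronwall's inequality and induction give $S_{p,i,l}\le Ce^{\kappa j}$. This proves \eqref{cumb}.

As a function of $H$, the trace satisfies \eqref{trace}: bound $K'(x,y)$ by $|K'|_\infty$ and apply \eqref{cumb} with two more indices. By the implicit function theorem, its derivatives in $(b,\psi)$ are finite sums over trees. One vertex is a derivative of the trace, the other vertices are derivatives of $\nabla W$, and the edges are products of $J$, $\partial_bJ$ and $I-JF''$. These matrices have bounded norm.

It remains to account for the field weights. An external index $y_r$ sits either on a vertex or on the matrix $\Gamma$ in $F''=(I-F''J)\Gamma$. In both cases it sits on a derivative of $W$ with $l\ge2$, which absorbs the weight because $|\psi_x-H_x|\le2$.
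\end{proof}

We turn to the bound on $\Gamma$. The reference operator is the Green function of a killed walk.

\begin{lemma}\label{killed}
Let $0\le v\le1$ be any function, let $0\le\theta<1$, and put $\lambda=1-\theta$ and $\G=(I-\theta vD)^{-1}$. Suppose that $\alpha\le\lambda/8$, or that $d\alpha\le1$ and $d\alpha^2\le\lambda/2$. Then $\G$ has nonnegative entries, and
$$
\|\G(1-\theta v)\|_\alpha\le4,\qquad\|\G\|_\alpha\le4/\lambda,\qquad\|\G\theta v\Delta\|_\alpha\le5.
$$
If $\theta\ge1/2$, then also $\|\G(1-v)\|_\alpha+\|\G\Delta\|_\alpha\le C$.
\end{lemma}

\begin{proof}
Lift everything to $\Z^d$ and consider the row of $x_0=0$. In the first case take $\omega(x)=e^{\alpha|x|}$. In the second take $\omega(x)=d^{-1}\sum_i\cosh(d\alpha x_i)$, for which $D\omega\le(1+d\alpha^2)\omega$. In both cases $\omega(0)=1$, $e^{\alpha|x|}\le2\omega(x)$ and $D\omega\le(1+\lambda/2)\omega$.

It follows that $(I-\theta vD)\omega\ge\frac12(1-\theta v)\omega$. Thus $\G((1-\theta v)\omega)\le2\omega$, which is the first bound. The others follow from $1-\theta v=\lambda+\theta(1-v)$ and $\G\theta v\Delta=I-\G(1-\theta v)$.
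\end{proof}

The same function $\omega$ shows that for $d\alpha\le1$
\begin{equation}\label{Dk}
\|D^k\|_\alpha\le2e^{kd\alpha^2},\qquad\|e^{-u\Delta}\|_\alpha\le2e^{ud\alpha^2}.
\end{equation}
In a step $j\ge1$ we have $J=bD-R$, where $R$ is a convex combination of $R_{j-1}$ and $R_j$. Let $\mu\ge\mu_j$ be its row sum. Since $D-D^\ell(I+D)/2=\Delta(D+\dots+D^{\ell-1}+D^\ell/2)$, we can write
\begin{equation}\label{R}
\mu D-R=\Delta T,\qquad\|T\|_{\alpha_j}\le0.03,\qquad\|R\|_{\alpha_j}\le3\mu.
\end{equation}
This also holds for $R=R_0$ and $j=0$, because $\|D^k\|_\alpha\le e^{k\alpha}$.

The following lemma is proved in the Appendix.

\begin{lemma}\label{rw}
\begin{enumerate}
\item For an integer $\nu\ge1$, $d\ge6\nu$ and even $\ell\in[4\nu,L^3]$, we have $|D^\ell|_\infty\le C_\nu(d\ell)^{-\nu}$. Moreover, $|D^\ell|_\infty\le C_d(\ell^{-d/2}+L^{-d})$.
\item Let $8d\alpha\le1$, $128d\alpha^2\le\lambda\le1$ and $d^{3/2}\alpha/2\le\gamma\le1$. Put $g=(\Delta+\lambda)^{-1}$. Every invariant $K$ with $K\mathbf1=0$ satisfies
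$$
\|gK\|_{2\alpha}\le Cd\gamma^{-6}\|K\|_\gamma.
$$
If $\pi$ is convolution with the probability measure on $\Z^d$ proportional to $e^{-\gamma|x|/4}$, then $\|\pi\|_{8\alpha}\le2$ and
$$
\|g(I-\pi)\|_{2\alpha}\le Cd^{3/2}\gamma^{-2}.
$$
\end{enumerate}
\end{lemma}

\begin{prop}\label{cov}
Let $j\ge1$. Assume \eqref{adm} and $\|E_i\|_{\alpha_i,8}\le\varepsilon_i$ for $i<j$. Consider a regular $J=bD-R$ in step $j$ for which $\sup_\psi\|F''-F_{j-1}''\|_{\alpha_j}\le2\varepsilon_j$. Then $\|\Gamma(H)\|_{\alpha_j}\le40/\mu$ for all $H\in\R^\Lambda$.
\end{prop}

\begin{proof}
Write $\alpha=\alpha_j$. We have $\|F''\|_\alpha\le1+C/d$. By \eqref{id} it suffices to prove
\begin{equation}\label{goal}
\|(I-F''J)^{-1}\|_\alpha\le20/\mu
\end{equation}
for every $\psi$. For $b<3/4$ this follows from $\|F''J\|_\alpha\le0.9$, so let $b\ge3/4$.

\smallskip\noindent\emph{Centring.}
Call $i<j$ \emph{old} if $\alpha_i\ge d^{3/2}\alpha$. The index $0$ is old. Every index that is not old has $\ell_i>\ell_j/d^3$. Hence $\widetilde F=F^\circ+\sum_{i\text{ old}}E_i$ satisfies $\|F''-\widetilde F''\|_\alpha\le\mu/d$. From now on, sums over $i$ run over old indices.

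Let $\chi$ be the largest row sum of $\widetilde F''$ at a constant field. For $F^\circ$ this row sum is an even function with a nondegenerate global maximum at $0$. So $\chi$ is attained at a field of size $O(d^{-2})$, and we move the origin of $\psi$ to that field. This changes the derivatives of $F^\circ$ of orders $2,3,4$ by $O(d^{-2})$ in the norms \eqref{norm}, and we absorb the change into $E_0$. At the price of a constant factor in the bounds on the $E_i$, we may thus assume that $\chi$ is attained at $0$. Put
$$
m=\tanh\psi,\quad v=1-m^2,\quad\theta=b\chi-\mu,\quad\lambda=1-\theta,\quad\G=(I-\theta vD)^{-1}.
$$
Then $\theta\ge1/2$, and \eqref{adm} gives $\lambda\ge\mu/2$. Lemma \ref{killed} applies with weight $2\alpha$, and Lemma \ref{rw}(2) applies with $\gamma_i=\alpha_i/2$.

Suppose that \eqref{goal} fails. Then there are a site $x_0$ and a function $w$ such that, with $\omega(x)=e^{\alpha|x-x_0|}$,
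$$
\max|w|/\omega=1,\qquad|\varphi|\le\lambda\omega/10,\qquad\text{where }\varphi=(I-F''J)w.
$$

\smallskip\noindent\emph{Expansion of the operator.}
Let $B_i(\psi)=bE_i''(\psi)D$, and write
$$
(B_iw)(x)=(B_i\mathbf1)(x)\,w(x)+\sum_zB_i(x,z)(w(z)-w(x)).
$$
We use the bounded coordinates $\xi=\arctan\psi$, for which $|\xi|\le2|m|$. Because of the field weights in \eqref{norm}, the first two $\xi$-derivatives of $B_i$ have norm $O(\varepsilon_i)$. Expand at $\xi=0$, with a quadratic remainder in the row sum and a linear remainder in the second sum.

The row sum has the expansion $c_i+c_i'\xi+K_i'\xi+\cdots$, where $c_i,c_i'$ are numbers and $K_i'$ is invariant with $K_i'\mathbf1=0$. By the centring, $\sum_ic_i'=0$. Put $K_i=B_i(0)-c_iD$, so that also $K_i\mathbf1=0$. Finally,
$$
w(x)(K_i'\xi)(x)=K_i'(\xi w)(x)-\sum_zK_i'(x,z)\xi_z(w(z)-w(x)).
$$
The Cauchy-Schwarz inequality now gives
\begin{equation}\label{taylor}
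\begin{gathered}
\sum_iB_iw=\sum_i\bigl(c_iDw+K_iw+K_i'(\xi w)+r_i\bigr),\qquad|r_i|\le C\varepsilon_ie_i,\\
e_i=\omega\,k_i(m^2)+\sqrt{k_i(m^2)\,\Omega_i},\qquad\Omega_i(x)=\sum_zk_i(x,z)(w(z)-w(x))^2.
\end{gathered}
\end{equation}
Here $k_i$ is a nonnegative matrix built from the absolute values of the Taylor remainders. It depends on $\psi$. Since \eqref{norm} allows any index to be the fixed one, we can normalize it so that both $k_i$ and its transpose have $\|\cdot\|_{\gamma_i}$-norm at most $1$. We also arrange that $(|K_i|+|K_i'|)(x,z)e^{\alpha|x-z|}\le C\varepsilon_ik_i(x,z)$.

The Hessian of the second term of $F^\circ$ is
$$
\frac{b^2}{4d}\bigl(\delta_{xy}v_x''(Dv)_x+D(x,y)v_x'v_y'\bigr).
$$
It differs from $-\frac{b^2}{2d}I$ by a matrix of range one whose absolute row sums are at most $C(m^2+Dm^2)/d$. Also $\|(F''-v)R\|_\alpha\le C\mu/d$, and $\sum_ic_i-b^3/(2d)=b\chi-b=O(1/d)$. Using \eqref{R}, we obtain $(I-\theta vD)w=\mathcal S$, where
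\begin{equation}\label{eq}
\begin{gathered}
\mathcal S=\varphi+v\Delta Tw+\sum_i\bigl(K_iw+K_i'(\xi w)+r_i\bigr)+r,\\
|r|\le\frac Cd(\lambda+m^2+Dm^2)\,\omega.
\end{gathered}
\end{equation}

\smallskip\noindent\emph{The error terms.}
Write $\G=\G(\Delta+\lambda)g$. Lemmas \ref{killed} and \ref{rw} give, for $p=0,1$,
\begin{equation}\label{e1}
\sum_i\bigl(\|\G K_i\|_{2\alpha}+\|\G K_i'\|_{2\alpha}\bigr)\le\frac Cd,\qquad\G(\omega^p|r|)\le\frac Cd\,\omega^{p+1}.
\end{equation}
For the term $Dm^2$ we used $\omega^{p+1}Dm^2\le C(I-\Delta)(\omega^{p+1}m^2)$.

The matrices $k_i$ are not translation invariant, so we smooth $\G$ before applying it to them. Let $\pi_i$ be the kernel of Lemma \ref{rw} for $\gamma_i$, and put $\G_i=\G\pi_i$ and $\sigma_i=d^{3/2}\gamma_i^{-2}$. Then
\begin{equation}\label{smooth}
\|\G-\G_i\|_{2\alpha}\le C\sigma_i.
\end{equation}
We have $\pi_i(x',x)\le e^{\gamma_i|x-z|/4}\pi_i(x',z)$. Together with the bound on the columns of $k_i$, this gives for $p=0,1,2$
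$$
\G_i\bigl(\omega^pk_i(m^2)\bigr)\le\G_i(\omega^pm^2)\le C\sigma_i\omega^p.
$$
For the same reason $(\pi_i\Omega_i)(x')\le4\sum_z\pi_i(x',z)(w(z)-c)^2$ for every constant $c$. Let $|\nabla w|^2(x)=\sum_zD(x,z)(w(z)-w(x))^2$. The two-sided geometric law has Poincar\'e constant $O(\gamma_i^{-2})$, and this constant is preserved under products. Hence
$$
\pi_i\Omega_i\le Cd\gamma_i^{-2}\,\pi_i|\nabla w|^2.
$$

Define $Y_i=\max\omega^{-2}\G_i|\nabla w|^2$ and $Y=Y_0$. By \eqref{smooth}, $Y_i\le Y+C\sigma_i$ for $i\ge1$. The last two displays and the Cauchy-Schwarz inequality give, for $p=0,1$,
$$
\G_i(\omega^pe_i)\le C\Bigl(\sigma_i+\sqrt{\sigma_id\gamma_i^{-2}Y_i}\Bigr)\omega^{p+1},\qquad\G_i\Omega_i\le Cd\gamma_i^{-2}Y_i\,\omega^2.
$$
Since $e_i\le C\omega$ and $\Omega_i\le C\omega^2$, replacing $\G_i$ by $\G'\in\{\G,\G_0\}$ adds at most $C\sigma_i$ to these coefficients. Now $\gamma_0$ is a constant and $\varepsilon_0=Cd^{-2}$, while $\gamma_i^{-2}=4d^4\ell_i$ and $\varepsilon_i=(d\ell_i)^{-20}$ for $i\ge1$. Therefore
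\begin{equation}\label{e2}
\begin{aligned}
\sum_i\varepsilon_i\G'(\omega^pe_i)&\le C\bigl(d^{-1/2}+d^{-3/4}\sqrt Y\bigr)\omega^{p+1},\\
\sum_i\varepsilon_i\G'\Omega_i&\le C\bigl(d^{-1/2}+Y/d\bigr)\omega^2.
\end{aligned}
\end{equation}

\smallskip\noindent\emph{An energy estimate.}
Pointwise,
\begin{align*}
w\mathcal S&=\tfrac12\Delta(w^2)+\tfrac12(1-\theta v)\bigl(w^2+D(w^2)\bigr)+\tfrac12\theta v|\nabla w|^2\\
&\ge\tfrac12\Delta(w^2)+\tfrac14|\nabla w|^2,
\end{align*}
because $|\nabla w|^2\le2(w^2+D(w^2))$. We apply the nonnegative matrix $\G_0$ and divide by $\omega^2$. Since $\pi_0$ commutes with invariant matrices, the term $\Delta(w^2)$ contributes $O(1)$. So do $w\varphi$ and $wv\Delta Tw=wv(\mu D-R)w$, which are $O(\lambda\omega^2)$. By \eqref{e1} and \eqref{smooth}, the term $wr$ contributes $O(\sigma_0/d)=O(d^{1/2})$. For the remaining terms,
$$
\bigl|wK_iw-\tfrac12K_i(w^2)\bigr|\le C\varepsilon_i\Omega_i,\qquad\bigl|wK_i'(\xi w)-K_i'(\xi w^2)\bigr|\le C\varepsilon_i\omega e_i.
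$$
Thus \eqref{e1} and \eqref{e2} give $Y\le C(d^{1/2}+Y/d+d^{-3/4}\sqrt Y)$, and so $Y\le Cd^{1/2}$.

\smallskip\noindent\emph{Conclusion.}
We have $w=\G\mathcal S$. By Lemma \ref{killed} and \eqref{R}, $|\G\varphi|\le0.4\,\omega$ and $|\G v\Delta Tw|\le0.3\,\omega$. By \eqref{e1} and \eqref{e2}, all other terms together are at most $Cd^{-1/2}\omega$. For large $d$ this contradicts $\max|w|/\omega=1$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Proposition \ref{flow}]
Let $\kappa$ be the exponent in \eqref{trace} for $k=8$. It does not depend on $\ell_0$. Choose an integer $\nu\ge\kappa+21$, and then an even $\ell_0\ge4\nu$ with $\mu_0\le a$.

In each step we use a continuity argument. For fixed $L$, the matrix $\Gamma$ is Lipschitz in $t$, uniformly in $H$. By \eqref{id}, a bound on $F''$ bounds $(I+J\Gamma)^{-1}$. So regularity persists, and $F''$ varies continuously in the supremum norm, for as long as $F''$ stays bounded.

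\smallskip\noindent\emph{Step $0$.}
Suppose that $\|F''-v\|_{\alpha_0}\le d^{-1/2}$ up to time $t$. If $b<3/4$, then $\|F''J\|_{\alpha_0}\le0.9$. Otherwise put $\theta=t(b-\mu_0)$, so that $t\le2\theta$ and $1-\theta\ge\mu_0/2$. We have
$$
I-F''J=I-\theta vD-tv\Delta T-(F''-v)J.
$$
By Lemma \ref{killed} and \eqref{R}, the last two terms have norm at most $0.3+Cd^{-1/2}$ after multiplication by $\G$. In both cases $\|\Gamma\|_{\alpha_0}\le C$. Now \eqref{id} and Lemmas \ref{init} and \ref{cum} give
$$
\Bigl\|F-\sum_x\log(2\cosh\psi_x)\Bigr\|_{\alpha_0,k}\le C/d
$$
for every $k$. This improves the supposition, which therefore holds throughout the step.

Next we identify the term of order $1/d$. For matrix-valued functions, let $O(\eta)$ refer to all derivatives in the norms \eqref{norm}, with the two matrix indices counted as sites without field weights. Iterating $\Gamma=F''(I+J\Gamma)$ with $F''=v+O(1/d)$ gives
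$$
\Gamma=v+vJv+vJvJ\Gamma+O(1/d).
$$
Insert this into $\Tr(K\Gamma)$, where $K=bD-R_0$ and $J=tK$. In a trace we may bound one factor by its largest entry, since the other factors still connect all indices. Thus the error term and all terms containing $R_0$ contribute $O(d^{-2})$. Also $\Tr(Dv)=0$.

Consider the derivatives of $\Tr(DvDvD\Gamma)$. If the fixed index $y_1$ falls on $\Gamma$, or if there is no such index, use $|D^3|_\infty\le Cd^{-2}$. If it falls on one factor $v$, sum over the site of the other one. This produces $D^2$, whose off-diagonal entries are $O(d^{-2})$. Its diagonal entries equal $1/(2d)$, and for these we bound the third factor $D$ by $1/(2d)$. We conclude that
$$
\partial_tF=\frac{tb^2}2\Tr(DvDv)+O(d^{-2})=\frac{tb^2}{4d}\langle v,Dv\rangle+O(d^{-2}).
$$
Integration and Lemma \ref{init} prove (1).

\smallskip\noindent\emph{Step $j\ge1$.}
Suppose that $\|F''-F_{j-1}''\|_{\alpha_j}\le2\varepsilon_j$ up to time $t$. Proposition \ref{cov} gives $\|\Gamma\|_{\alpha_j}\le40/\mu_j$. By \eqref{id}, \eqref{trace} and Lemma \ref{rw}(1),
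$$
\|F-F_{j-1}\|_{\alpha_j,8}\le C\ell_j^\kappa|R_{j-1}-R_j|_\infty\le Cd^{-\nu}\ell_j^{\kappa-\nu}\le\varepsilon_j
$$
for large $d$. This improves the supposition, and (2) follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abs}]
We now mark finite-volume quantities with a superscript $L$.

\smallskip\noindent\emph{The thermodynamic limit.}
Wherever $f_j^L$ is defined, it is within $O(1/d)$ of $\log(2\cosh\psi)$ in $C^8$. So $b\chi_j^L(b)$ is increasing, with slope $1+O(1/d)$. By induction, using $\varepsilon_j\ll\mu_{j+1}$, condition \eqref{adm} defines an interval $[0,b_j^L]$. Its endpoint solves $b\chi^L_{j-1}(b)=1+\mu_j/4$.

At a constant field let $u>0$ be the row sum of $\Gamma$. Then $\partial_\psi^2f_j^L=u/(1+(b-\mu_j)u)$. The denominator is positive by regularity along the path, so $f_j^L$ is convex. Let $(f_j^L)^*$ be its Legendre transform in $\psi$, and put $U_j^L=(f_j^L)^*-bm^2/2$. Since $(b-\mu_j)\chi_j^L<1$, the function $U_j^L+\mu_jm^2/2$ is convex. The definition of $F$ then says that the pressure at coupling $J_j$ and constant field $H$ is
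\begin{equation}\label{pj}
p_j^L(b,H)=\max_m\bigl\{Hm-U_j^L(b,m)-\tfrac12\mu_jm^2\bigr\}.
\end{equation}

For fixed $j$ these pressures converge as $L\to\infty$. The uniform $C^8$ bounds imply, by induction on $j$, that $b_j^L\to b_j$ and $f_j^L\to f_j$ locally in $C^7$ on $[0,b_j)\times\R$. All the bounds above, and \eqref{pj}, pass to the limit. Put $b_*=\lim_jb_j$. By \eqref{Ej}, $f_j\to f$ in $C^7([0,b_*]\times\R)$, with error $O(\mu_j^{20})$. With $\chi=\max_\psi\partial_\psi^2f$, we get
\begin{equation}\label{bstar}
b_*\chi(b_*)=1,\qquad b_j-b_*>\mu_j/5.
\end{equation}

The form of $F^\circ$ gives $\chi(b)=1-b^2/(2d)+O(d^{-2})$, and hence the expansion of $b_*$. The maximum defining $\chi(b)$ is attained near $0$, where $\partial_\psi^4f<0$, so it is attained only once. Thus $b\,\partial_\psi^2f\le1$ on $[0,b_*]\times\R$, with equality at exactly one point. Now $U=f^*-bm^2/2$ satisfies (1) and is strictly convex in $m$. Since $|p_j-p|\le\mu_j/2$, letting $j\to\infty$ in \eqref{pj} proves (2).

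At $(b_*,m_*)$ we have $m_*=O(1/d)$ and
\begin{equation}\label{cusp}
\partial_m^2U=\partial_m^3U=0,\quad\partial_m^4U=2+O(1/d),\quad\partial_b\partial_m^2U=-1+O(1/d).
\end{equation}

\smallskip\noindent\emph{Finite-size corrections.}
Fix $b=b_*$ and let $L$ be large in terms of $d$. Suppose first that $\ell_j\le L^2/(\log L)^4$ and $b_*\le b_j^L$. We claim that
\begin{equation}\label{loc}
\sup_\psi|\partial_\psi^l(f_j^L-f_j)|\le C_dL^{-d},\qquad l=1,2.
\end{equation}
Conditioning on some spins is a limit of changes of the field. Under any such conditioning, choose $H_y$ so that $s_y$ has mean zero. Then the conditional means of $s_0$ given $s_y=1$ and $s_y=-1$ differ by $2\Gamma(0,y)$. So changing a fixed spin at $y$ changes $\E s_0$ by at most $80\mu_j^{-1}e^{-\alpha_j|y|}$.

Since $\alpha_jL\ge d^{-2}(\log L)^2$, fixing all spins outside $[-L/8,L/8]^d$ to $+1$ changes $\E s_0$ by less than any power of $1/L$. The same holds on every sufficiently large torus. By Condition $(a,M)$ and \eqref{R}, the conditional Hamiltonians on the two tori also differ by less than any power of $1/L$, up to an additive constant. Hence so do the two magnetizations. At constant field these solve $m=\partial_\psi f_j^L(H+(b-\mu_j)m)$, which gives \eqref{loc} for $l=1$ with any power of $1/L$. Interpolation with the bounded third derivative gives the case $l=2$.

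For the remaining scales $\ell_j\le L^3$, and for the tail of the series defining $f$, use the first bound in \eqref{Ej} and the second bound in Lemma \ref{rw}(1). These increments sum to at most $\eta:=C_dL^{\kappa-d}$, after enlarging $\kappa$. Thus $|\chi_j^L(b_*)-\chi(b_*)|\le\varepsilon_j+2\eta$. For $d>\kappa+4$ this is much smaller than $\mu_{j+1}$. By induction, $b_*$ satisfies \eqref{adm} on the torus for all $j$ with $\ell_j\le L^3$. Let $j$ be the last such index, and put $\mu=\mu_j\asymp L^{-3}$. Then
\begin{equation}\label{close}
|\partial_mU_j^L-\partial_mU|\le C\eta\qquad\text{for }|m|\le1/2.
\end{equation}

\smallskip\noindent\emph{The limit law.}
We finish with a Hubbard-Stratonovich transform, as in \cite{EN,EW}. Let $\bar s=n^{-1}\sum_xs_x$. On functions of mean zero, $R_j$ has norm at most $e^{-cL/d}$. So $\langle s,R_js\rangle=\mu n\bar s^2+O(ne^{-cL/d})$.

Let $Z$ be an independent standard normal variable. Up to a factor $1+O(ne^{-cL/d})$, the density of $\bar s+Z/\sqrt{\mu n}$ at $u$ is proportional to $\exp(n[p_j^L(b_*,H_*+\mu u)-\mu u^2/2])$. By \eqref{pj}, this is proportional to $e^{-n\widetilde V(u)}$, where
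$$
\widetilde V(u)=\min_m\bigl\{V^L(m)+\tfrac12\mu(m-u)^2\bigr\},\qquad V^L(m)=U_j^L(m)-U_j^L(m_*)-H_*(m-m_*).
$$
Write $m=m_*+x'n^{-1/4}$ and $u=m_*+xn^{-1/4}$. For $|m|\le1/2$, \eqref{cusp} and \eqref{close} give
$$
\bigl|nV^L(m)-A'x'^4/4\bigr|\le C_dL^\kappa n^{-1/4}(1+|x'|^5).
$$
Moreover, $nV^L(m)\ge cx'^4-C$ for all $m$. For $|m|>1/2$ this follows by comparison with $U^{\rm CW}$.

The penalty term, multiplied by $n$, equals $\mu n^{1/2}(x-x')^2/2$. Hence $n\widetilde V\ge cx^2-C$ everywhere. For $|x|\le\log n$ the minimizer satisfies $|x-x'|\le L^2n^{-1/4}$, and therefore
$$
|n\widetilde V(u)-A'x^4/4|\le C_dL^{\kappa+3}n^{-1/4}.
$$
So $n^{1/4}(\bar s-m_*)+Z\mu^{-1/2}n^{-1/4}$ is within $C_dL^{\kappa+3}n^{-1/4}$ of $Z_{A'}$ in total variation. The Gaussian term exceeds $L^2n^{-1/4}$ with probability $O(e^{-cL})$, and $Z_{A'}$ has a bounded density. Since $L=n^{1/d}$, this proves (3).
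\end{proof}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}]
Apply Theorem \ref{abs} to the model of Lemma \ref{reduce}, and put
$$
V(\beta,\rho)=U(b(\beta),2\rho-1)-c_1(\beta)(2\rho-1).
$$
Define $\beta_*$ by $b(\beta_*)=b_*$, and let $\rho_*=(1+m_*)/2$. With derivatives taken at $(\beta_*,\rho_*)$, set
$$
h_*=\partial_\rho V,\qquad\varsigma=\partial_\beta\partial_\rho V,\qquad A=\tfrac16\partial_\rho^4V,\qquad B=-\partial_\beta\partial_\rho^2V.
$$
Comparison with $U^{\rm CW}$ gives the stated approximate values. Theorem \ref{T3} is now Theorem \ref{abs}(3).

For $\beta\le\beta_*$, the density $\rho(\beta,h)$ is the unique minimizer of $V(\beta,\rho)-h\rho$. For $\beta<\beta_*$, the equations $m=\partial_\psi f$ and $H=\psi-bm$ show that it is continuously differentiable, with $\sup_h\partial_h\rho=1/\min_\rho\partial_\rho^2V$. By \eqref{cusp} this minimum is asymptotic to $B(\beta_*-\beta)$. This proves Theorem \ref{T1}(1).

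For $\beta>\beta_*$ the flow must be stopped. Let $b=b(\beta)$, and let $j$ be the largest index with $b-b_*\le\mu_j/5$. Then $\mu=\mu_j\asymp\beta-\beta_*$, and $b<b_j$ by \eqref{bstar}. We follow the idea of Biskup and Chayes \cite{BC}, with $U_j$ in place of the mean field free energy. For $u\in\R$, \eqref{pj} gives
\begin{align*}
\Theta(u)&:=\max_m\bigl\{Hm-U_j(b,m)-\tfrac12\mu(m-u)^2\bigr\}\\
&=p(b,H)+\lim_{L\to\infty}\frac1n\log\E\,e^{-\frac12\langle s-u,R_j(s-u)\rangle},
\end{align*}
where $\E$ refers to \eqref{potts}. As $R_j$ is nonnegative definite, $\Theta\le p(b,H)$.

The infrared bound \cite{FSS} states that for even $L$ and every nonzero momentum $k$,
$$
\frac1n\E\Bigl|\sum_xe^{ik\cdot x}s_x\Bigr|^2\le\frac4{\beta(1-\hat D(k))},\qquad\hat D(k)=\frac1d\sum_i\cos k_i.
$$
It holds for every $h$, because the field can be included in the single-spin measure. Suppose that $p(b,\cdot)$ is differentiable at $H$, with derivative $u$. Then $\bar s\to u$ in probability. Jensen's inequality and Lemma \ref{rw}(1) yield
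$$
p(b,H)-\Theta(u)\le C\int\frac{\hat R_j(k)}{1-\hat D(k)}\frac{dk}{(2\pi)^d}\le C\mu\sum_{l\ge\ell_j}|D^l|_\infty\le C\mu^{20},
$$
where $D$ now acts on $\Z^d$. By continuity this also holds at every $H$, with $u$ equal to either one-sided derivative.

Define $V_j$ from $U_j$ in the same way as $V$ from $U$. We have shown that each of $\rho_\pm(\beta,h)$ is within $C\mu^9$ of a point at which $V_j(\beta,\rho)-h\rho$ exceeds its minimum by at most $C\mu^{20}$.

The derivatives of $V_j$ are uniformly bounded, and at $\beta_*$ they differ from those of $V$ by $O(\mu^{20})$. So on $[1/4,3/4]$, in the $C^1$ norm,
$$
V_j(\beta,\cdot)=V(\beta_*,\cdot)+(\beta-\beta_*)\partial_\beta V(\beta_*,\cdot)+O\bigl((\beta-\beta_*)^2\bigr).
$$
For $\beta\le\beta_*$ the same expansion holds for $V$, and in that case we read $V$ for $V_j$ below. Put $\beta=\beta_*+\tau\epsilon^2$, $h=h_*+\varsigma\tau\epsilon^2+y\epsilon^3$ and $\rho=\rho_*+\epsilon x$, with $\tau$ and $y$ bounded. For bounded $x$, \eqref{cusp} gives
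$$
\frac{V_j(\beta,\rho)-V_j(\beta,\rho_*)-h(\rho-\rho_*)}{\epsilon^4}=\frac A4x^4-\frac B2\tau x^2-yx+O(\epsilon).
$$
The left side is at least $cx^4-C$ for all $\rho\in[0,1]$. Outside $[1/4,3/4]$ this follows by comparison with $U^{\rm CW}$. Hence the distance from $(\rho_\pm-\rho_*)/\epsilon$ to the set of global minimizers of the quartic polynomial tends to zero with $\epsilon$. The convergence is uniform in $d$, $q$ and bounded $\tau,y$. This proves Theorem \ref{T1}(2).

Finally take $\tau=1$ and $|y|\le1$. Every global minimizer of the polynomial has $|x|\ge\sqrt{B/A}$, and it has the sign of $y$ if $y\ne0$. So for $\epsilon$ below an absolute constant, the nondecreasing function $y\mapsto(\rho_+-\rho_*)/\epsilon$ changes sign on $[-1,1]$ without taking any value of modulus below $\frac12\sqrt{B/A}$. It must jump across this gap at a unique point $y(\epsilon)$, which defines $h_T(\beta)$. Theorem \ref{T1}(2), applied at each fixed $y\ne0$, shows that $y(\epsilon)\to0$. The values on the two sides of the jump therefore converge to $\pm\sqrt{B/A}$. This proves Theorem \ref{T2}.
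\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{rw}]
(1) For even $\ell$ we have $|D^\ell|_\infty=\E X_d^\ell$, where $X_d=d^{-1}\sum_{i\le d}\cos k_i$ and the $k_i$ are independent and uniform on the $L$ momenta of the cycle. The bound $C_d(\ell^{-d/2}+L^{-d})$ is the usual heat kernel estimate on the torus.

The summands of $X_d$ are bounded and centred, so $\E X_d^{4\nu}\le C_\nu d^{-2\nu}$. By Jensen's inequality, the even moments of $X_d$ decrease with $d$. The heat kernel estimate in dimension $6\nu$ therefore gives
$$
\E X_d^{2\ell-4\nu}\le C_\nu(\ell^{-3\nu}+L^{-6\nu})\le C_\nu\ell^{-2\nu}.
$$
Now apply the Cauchy-Schwarz inequality to $X_d^{2\nu}X_d^{\ell-2\nu}$.

(2) It suffices to work on $\Z^d$. Indeed, an invariant kernel on the torus can be lifted by spreading each entry evenly over its shortest representatives, and periodization does not increase the norms.

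Let $P_u=e^{-u\Delta}$, so that $g=\int_0^\infty e^{-\lambda u}P_u\,du$. The kernel $P_u$ is a product of one-dimensional heat kernels at time $u/d$. Hence each of its fourth differences has $\ell^1$ norm at most $C(1+u/d)^{-2}$, with $C$ independent of $d$.

If a function on $\Z^d$ has all fourth differences bounded by $\eta$, then it differs from its cubic Newton polynomial at $0$ by at most $\eta|y|^4$ at the point $y$. This follows by summing four times along a geodesic. By duality, every kernel $K'$ whose moments of order at most three vanish satisfies
\begin{equation}\label{four}
\|K'P_u\|_0\le C(1+u/d)^{-2}\sum_y|K'(y)|\,|y|^4.
\end{equation}
Weights are restored by H\"older's inequality and \eqref{Dk}:
\begin{equation}\label{hold}
\|K'P_u\|_{2\alpha}\le Ce^{\lambda u/2}\,\|K'P_u\|_0^{3/4}\,\|K'\|_{8\alpha}^{1/4}.
\end{equation}

Given $K$, put $c=\sum_yK(y)\sum_iy_i^2$ and $K'=K+c\Delta$. By invariance, the moments of $K'$ of order at most three vanish. Also $|c|+\|K'\|_\gamma\le C\gamma^{-2}\|K\|_\gamma$. Integrating \eqref{hold} and using \eqref{four} gives $\|gK'\|_{2\alpha}\le Cd\gamma^{-6}\|K\|_\gamma$. Since $g\Delta=I-\lambda g$ has bounded norm, the bound on $gK$ follows.

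The kernel $\pi$ is a product of two-sided geometric laws, each with variance $\mathsf v\asymp\gamma^{-2}$. Hence $\|\pi\|_{8\alpha}\le(1+C\alpha/\gamma)^d\le2$. Put $u_0=d\mathsf v$. By \eqref{Dk}, $\|P_u\|_{8\alpha}\le C$ for $u\le u_0$. The one-dimensional factors of $\pi$ and $P_{u_0}$ have the same first three moments, and their fourth moments are $O(\gamma^{-4})$. Replacing one factor at a time and using \eqref{four}, we get
$$
\|(\pi-P_{u_0})P_u\|_0\le\min\{2,\;Cd^3\gamma^{-4}u^{-2}\}.
$$
By \eqref{hold}, $\|g(\pi-P_{u_0})\|_{2\alpha}\le Cd^{3/2}\gamma^{-2}$. Finally, $g(I-P_{u_0})=g\Delta\int_0^{u_0}P_u\,du$ has norm at most $Cu_0\le Cd\gamma^{-2}$.
\end{proof}

\end{document}
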